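\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cg}{\mathcal G}\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}\newcommand{\id}{\operatorname{Id}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Squeezing arbitrary domains in dimension $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\subset\C^2$ be a compact set with connected complement. We prove that $X$ embeds symplectically into the product of a small surface of genus two with a large disc, and that the volume of this product can be taken arbitrarily close to that of $X$. Genus one does not suffice. It follows that $X$ and sixteen large equal balls can be packed into a ball with volume as the only constraint.
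\end{abstract}

\section{Introduction.}

This paper asks how small a symplectic $4$-manifold of fixed topology can be, if it is to contain a given subset of $\C^2$. We give $\C^2$ its standard form $\omega$ and Lebesgue measure $\vol$. We write $D(r)\subset\C$ for the centered open disc of area $r$, and
$$
B(R)=\{\pi|z|^2+\pi|w|^2<R\},\qquad L(a,b)=\partial D(a)\times\partial D(b).
$$
By $\Sigma(A)$ we mean a compact connected oriented surface $\Sigma$, with or without boundary, carrying an area form of total area $A$. A compact set is said to embed when one of its open neighbourhoods does.

For balls and polydisks as targets, the volume of a set says little about where it fits. Hind and Opshtein \cite{HO} proved that the torus $L(1,x)$, $x\geq1$, which has no volume, can be moved into $B(R)$ by a Hamiltonian diffeomorphism exactly when $R>\min(1+x,3)$. They found similar thresholds for polydisks $D(A)\times D(K)$. They also observed that the polydisk bounded by the torus is much harder to squeeze than the torus itself. Our main result is that two handles on the first factor of a long polydisk remove every obstruction but volume, whatever the source.

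\begin{thm}\label{thm:main}
Let $X\subset\C^2$ be compact with connected complement, and let $V>\vol X$. There is $K_0$ such that, for every $K\geq K_0$ and every surface $\Sigma$ of genus at least $2$, a contractible open neighbourhood of $X$ embeds symplectically into
$$
\Sigma(V/K)\times D(K).
$$
\end{thm}

The target has volume $V$, so the condition $V>\vol X$ is optimal. A contractible neighbourhood of $X$ contains all bounded components of $\C^2\setminus X$, so the hypothesis on the complement is needed too. Nothing is assumed about the regularity of $X$ or the dynamics on its boundary. The genus does not depend on $X$, and it cannot be lowered.

\begin{thm}\label{thm:obs}
Let $X\subset\C^2$ be a smooth compact star-shaped domain, and let $T$ be the least period of a closed Reeb orbit on $\partial X$. If $X$ embeds symplectically into $\Sigma(A)\times D(K)$, with $\Sigma$ of genus one, then $AK\geq T^2/4$. In particular, there are star-shaped domains of arbitrarily small volume that embed in no such product of volume less than $1/4$.
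\end{thm}

The difference between the two cases is that $\Z^2$ is amenable while the fundamental group of a surface of genus two is not. Theorem \ref{thm:main} also gives full packings of the ball itself, in which one of the pieces has arbitrary shape.

\begin{thm}\label{thm:ball}
Let $X$ and $V$ be as in Theorem \ref{thm:main}, and let $d\geq4$ be an integer. For all sufficiently large $R$, the disjoint union of $X$ and $d^2$ closed balls of capacity $\kappa$ embeds symplectically into $B(R)$, where $\kappa$ is defined by $d^2\kappa^2/2+V=R^2/2$.
\end{thm}

We now return to Lagrangians. A closed Lagrangian surface in $\C^2$, connected or not, has measure zero and connected complement. So it can be squeezed into a product of arbitrarily small volume. The same holds for the hypersurface $\overline{D(a)}\times\partial D(b)$, and this has a dynamical consequence.

\begin{thm}\label{thm:lag}
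Let $V>0$ and $N\geq1$, and let $\Sigma$ have genus at least $2$. For all large $K$, the manifold $\Sigma(V/K)\times D(K)$ contains a Lagrangian torus $L$ with the following properties.
\begin{enumerate}
\item $L$ is the image of $L(1,1)$ under a symplectic embedding of a contractible open set. In particular it is monotone, and every disc with boundary on $L$ has integer area.
\item There is a compactly supported Hamiltonian diffeomorphism $\psi$ for which $L,\psi(L),\dots,\psi^{N-1}(L)$ are pairwise disjoint.
\end{enumerate}
\end{thm}

So in dimension $4$, even for a Clifford torus of fixed size and a fixed ambient topology, the volume bounds neither the packing number nor the first return time. For Lagrangian packing and recurrence we refer to \cite{GG,PS,HK}, and to \cite{BS,Sm} for non-monotone tori that never return. The ambient form in Theorem \ref{thm:lag} depends on $N$. We do not settle whether a fixed $4$-ball can contain infinitely many disjoint Hamiltonian images of one torus.

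Let us compare with earlier work. Polterovich's linear embedding of a ball into $T^2(A)\times\R^2$, described in \cite{Gu}, shows that every compact set fits into $T^2(A)\times D(K)$ once $AK$ is large. Theorem \ref{thm:main} determines the least possible value of $AK$ for genus at least two. Volume-filling embeddings into ruled surfaces are known for balls \cite{Bi}, and Schlenk \cite{Sc} showed that skinny polydisks asymptotically fill every connected symplectic manifold of finite volume. In these results the source has a special shape.

The use of commutators of Hamiltonian diffeomorphisms in packing problems is due to Edtmair \cite{Ed}. The recent solution of the higher-dimensional ball packing problem \cite{OA} uses one handle to even out a concave toric function, through an inequality of the same type as Lemma \ref{le:average} below. Our source is arbitrary, and Theorem \ref{thm:obs} shows that one handle cannot be enough. We use a first handle to divide a Hamiltonian flow into many short ones with disjoint supports, by the trick of Sikorav \cite{Si} (see also \cite{BIP}). A second handle then replaces each short flow by its mean value. The passage from an arbitrary set to a Hamiltonian flow is a variant of multiple symplectic folding \cite{Sc}.

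\paragraph{Outline of the paper.} Section \ref{sec:frame} explains how a relation between Hamiltonian diffeomorphisms of a disc produces an embedding into $\Sigma\times D(K)$. The relation we need is established in section \ref{sec:prelim}. The obstruction, Theorem \ref{thm:obs}, is proved in section \ref{sec:obs}. In section \ref{sec:constr} we carry out the folding and prove Theorem \ref{thm:main}. Theorems \ref{thm:ball} and \ref{thm:lag} are deduced in section \ref{sec:appl}.

\section{Geometric framework}\label{sec:frame}

Let $D=D(K)$. Hamiltonians on $D$ have compact support, and in a smooth family the supports lie in a fixed compact set. We define $X_H$ by $\iota_{X_H}\omega=dH$. The flow is $\phi^t_H$, and $\phi_H=\phi^1_H$. The time-one maps form a group $\cg(D)$, in which we write $[a,b]=aba^{-1}b^{-1}$.

\paragraph{Caps.} For $\phi\in\cg(D)$ consider the mapping torus
$$
M_\phi=(\R\times\R\times D)\big/\,(r,t+1,w)\sim(r,t,\phi(w)),
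$$
with the form $dr\wedge dt+\omega$. Polar coordinates give a symplectic embedding
$$
j:M_{\id}\cap\{r>0\}\to\C\times D,\qquad j(r,t,w)=\big(\sqrt{r/\pi}\,e^{2\pi it},w\big).
$$
If $H$ is $1$-periodic in time, then
$$
\Theta_H(r,t,w)=\big(r+H_t(\phi_H^tw),\,t,\,\phi_H^tw\big)
$$
defines a symplectomorphism $M_{\phi_H}\to M_{\id}$. Indeed, the pull-back of $\omega$ acquires the term $dt\wedge d(H_t\circ\phi^t_H)$, and that of $dr\wedge dt$ acquires the opposite term. The map $\Theta_H$ takes $\{r=c\}$ to the graph $\{r=c+H_t(w)\}$.

\begin{definition}
A \emph{cap} of area $c>0$ and holonomy $\phi$ is a closed set $Z\subset\C\times D$ with a \emph{collar}. The collar is a symplectic embedding $e$ of $\{|r-c|<\delta\}\subset M_\phi$ into $\C\times D$, which sends $\{r=c\}$ onto $\partial Z$ and $\{r<c\}$ into $Z$. We require that $Z$ agree with $\overline{D(c)}\times D$ outside a compact subset of $\C\times D$, and that $e=j$ for $w$ near $\partial D$.
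\end{definition}

If $c+H>0$, the region $Z_H(c)$ below $j(\{r=c+H\})$ is a cap with holonomy $\phi_H$ and collar $j\circ\Theta_H$. We call $Z_0(c)=\overline{D(c)}\times D$ the trivial cap.

\paragraph{Closing up a cap.} The next proposition is the only place where the handles appear geometrically.

\begin{proposition}\label{prop:glue}
Let $\Sigma=\Sigma(A)$ have genus $2$ and one boundary component. Suppose given the following data, depending smoothly on $s\in[0,1]$: a cap $Z^s$ of area $c_s$ and holonomy $\phi_s$, a $1$-periodic Hamiltonian $Q_s$, and elements $a_s,b_s,a'_s,b'_s$ of $\cg(D)$, such that
\begin{equation}\label{eq:rel}
\phi_{Q_s}\,\phi_s=[a_s,b_s]\,[a'_s,b'_s].
\end{equation}
Assume that at $s=0$ the cap is trivial, $Q_0=0$, and the four elements are the identity. If
\begin{equation}\label{eq:area}
c_s+\max(-Q_s)<A
\end{equation}
holds for $s=1$, then $\Int Z^1$ embeds symplectically into $\Sigma\times D$.
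\end{proposition}

\begin{proof}
\textbf{Step 1.} Suppose first that \eqref{eq:area} holds for every $s$. Choose $c'_s$ smoothly with $\max(-Q_s)<c'_s<A-c_s$. Choose also a smooth family of disjoint area-preserving embeddings of $\overline{D(c_s)}$ and $\overline{D(c'_s)}$ into $\Int\Sigma$. Let $\Sigma_s$ be the complement of the two open discs.

The group $\pi_1(\Sigma_s)$ is generated by two pairs of handle loops and three boundary loops, subject to the usual single relation. By \eqref{eq:rel}, it has a representation in $\cg(D)$, smooth in $s$, whose flat $D$-bundle $E_s$ has holonomy $\phi_s$ and $\phi_{Q_s}$ around the two discs and trivial holonomy around $\partial\Sigma$. Conventions on order and orientation play no role here, since inverses and conjugates of a product of two commutators are again such products.

The bundle $E_s$ is a quotient of $\widetilde\Sigma_s\times D$ and inherits the product symplectic form. It is trivialized near $\partial D$ and near $\partial\Sigma$. In polar coordinates around the two discs, it is identified with the sides $\{r\geq c_s\}$ and $\{r\geq c'_s\}$ of the two mapping tori. We use the collars to glue in the caps $Z^s$ and $Z_{Q_s}(c'_s)$.

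This gives a smooth family of symplectic manifolds $N_s\supset\Int Z^s$. Each is identified with $\Sigma\times D$ outside a compact subset of the interior, and $N_0=\Sigma\times D$. Trivializing the family, we get symplectic forms $\Omega_s$ on $\Sigma\times D$. They agree with the product form $\Omega_0$ outside a fixed compact subset of $\Int\Sigma\times D$. Now
$$
H^2_c(\Int\Sigma\times D;\R)\cong H^0_c(\Int\Sigma;\R)=0,
$$
so $\partial_s\Omega_s$ has a smooth family of compactly supported primitives. By Moser's argument, $N_1$ is symplectomorphic to $\Sigma\times D$.

\textbf{Step 2.} We reduce to Step 1 by rescaling. For $\lambda\in(0,1]$, dilating $\C^2$ by $\sqrt\lambda$ turns the data into data of the same kind over $D(\lambda K)$, which we extend trivially over $D$. The relation \eqref{eq:rel} persists, and the left side of \eqref{eq:area} is multiplied by $\lambda$. For some small $\lambda_0$, the whole rescaled family therefore satisfies \eqref{eq:area}. We continue this family by the rescalings of the data at $s=1$, with $\lambda$ increasing from $\lambda_0$ to $1$. After reparametrization the concatenation is smooth. It starts with trivial data, ends with the original data at $s=1$, and satisfies \eqref{eq:area} throughout.
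\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Averages along orbits.}

We use the following theorem of Fayad and Katok \cite[Section 3]{FK}. \emph{The closed disc has a smooth area- and orientation-preserving diffeomorphism with exactly three ergodic invariant probability measures: the normalized area, the Dirac mass at the center, and a measure carried by the boundary.}

\begin{lemma}\label{le:average}
Let $U=D(k)$, let $H\in C_c^\infty(U)$, and let $\mu>\max\big(0,\frac1k\int_UH\big)$. There are $b\in\cg(U)$ and $u\in C_c^\infty(U)$ such that
$$
H+u\circ b-u<\mu .
$$
\end{lemma}

\begin{proof}
Choose a closed disc $U'\subset U$ containing $\supp H$ in its interior, so large that the mean of $H$ over $U'$ is less than $\mu$. Let $b$ be a Fayad--Katok diffeomorphism of $U'$, conjugated so that its interior fixed point lies outside $\supp H$. An area- and orientation-preserving diffeomorphism of $U'$ is generated by a Hamiltonian that vanishes on $\partial U'$. Extending this Hamiltonian, we extend $b$ to an element of $\cg(U)$.

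The integral of $H$ is less than $\mu$ for each of the three ergodic measures. By the Krylov--Bogolyubov argument, for some $N$ the average
$$
\widehat H=\frac1N\sum_{i=0}^{N-1}H\circ b^i
$$
is less than $\mu$ at every point of $U'$. Outside $U'$ it vanishes. The function $u=\frac1N\sum_{i=0}^{N-1}(N-1-i)\,H\circ b^i$ satisfies $H+u\circ b-u=\widehat H$.
\end{proof}

\subsection{Two commutators.}

We will need the following elementary fact.
\begin{equation}\label{eq:lanes}
\parbox{0.85\textwidth}{If $mk<K$, there is $g\in\cg(D(K))$ for which the discs $g^i(D(k))$, $0\leq i<m$, are pairwise disjoint.}
\end{equation}
To see it, cut off the rotation by $2\pi/m$ near $\partial D(K)$. Then conjugate by an element of $\cg(D(K))$ that moves $\overline{D(k)}$ into one sector.

\begin{proposition}\label{prop:comm}
Let $U=D(k)$, and let $H_s\in C_c^\infty(U)$, $s\in[0,1]$, be a smooth path with $H_s=0$ for $s\leq1/2$. Let $V>\max(0,\int_UH_1)$. For all sufficiently large $K$ there are smooth families $Q_s,a_s,b_s,a'_s,b'_s$ on $D(K)$, trivial at $s=0$, such that
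$$
\phi_{Q_s}\,\phi_{H_s}=[a_s,b_s]\,[a'_s,b'_s]\qquad\text{and}\qquad\max(-Q_1)<V/K .
$$
\end{proposition}

\begin{proof}
We treat $H=H_1$ first. Choose $V'$ with $\max(0,\int_UH)<V'<V$, and apply Lemma \ref{le:average} with $\mu=V'/k$ to get $b$ and $u$. Let $m$ be the integer with $mk<K\leq(m+1)k$. Put $h=1/m$, and take $g$ from \eqref{eq:lanes}. Since the discs $g^i(U)$ are disjoint, the formula
$$
\Delta(f)=\prod_{i=0}^{m-1}g^ifg^{-i}
$$
defines a homomorphism $\cg(U)\to\cg(D(K))$.

\textbf{Step 1 (the first handle).} Write $\phi^t=\phi_H^t$ and set
$$
a=\prod_{i=0}^{m-2}g^i\,\phi^{(i+1)h-1}\,g^{-i}.
$$
The commutator $[a,g]=a\cdot ga^{-1}g^{-1}$ equals $\phi^{h-1}$ on $U$. On $g^i(U)$, for $1\leq i\leq m-1$, it equals $g^i\phi^hg^{-i}$. Hence
\begin{equation}\label{eq:first}
[a,g]\,\phi_H=\Delta(\phi^h).
\end{equation}

\textbf{Step 2 (the second handle).} Consider the path
$$
\psi_t=\phi^t_{hH}\,\phi^t_{hu\circ b}\,\phi^t_{-hu}
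$$
in $\cg(U)$. Since $\phi^t_{hu\circ b}=b^{-1}\phi^t_{hu}b$, its endpoint is $\psi_1=\phi^h\,[b^{-1},\phi_{hu}]$. The path is generated by
$$
h\Big(H+u\circ b\circ(\phi^t_{hH})^{-1}-u\circ(\phi^t_{hH}\phi^t_{hu\circ b})^{-1}\Big).
$$
The functions $H,u$ and the map $b$ do not depend on $h$, and the flows in this formula converge uniformly to the identity as $h\to0$. For large $K$ this Hamiltonian is therefore less than $h\mu$ everywhere. So the inverse path $\psi_t^{-1}$ is generated by a Hamiltonian $P>-h\mu$, and
\begin{equation}\label{eq:second}
\phi_P\,\phi^h=[\phi_{hu},b^{-1}].
\end{equation}

\textbf{Step 3.} Let $Q=\sum_{i=0}^{m-1}P\circ g^{-i}$, so that $\phi_Q=\Delta(\phi_P)$. The summands have disjoint supports, so $Q>-h\mu$. By \eqref{eq:first} and \eqref{eq:second},
$$
\phi_Q\,[a,g]\,\phi_H=\Delta(\phi_P\phi^h)=[\Delta(\phi_{hu}),\Delta(b^{-1})].
$$
Consequently
\begin{equation}\label{eq:final}
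\phi_Q\,\phi_H=\big[\phi_Qg\phi_Q^{-1},\,\phi_Qa\phi_Q^{-1}\big]\,\big[\Delta(\phi_{hu}),\Delta(b^{-1})\big].
\end{equation}
We reparametrize time, with speed at most $1+\eps$ and zero near $t=0,1$, to make $Q$ periodic. Then
$$
\max(-Q)\leq(1+\eps)\frac{V'}{mk}\leq(1+\eps)\,\frac{m+1}{m}\,\frac{V'}K ,
$$
which is less than $V/K$ when $\eps$ is small and $K$ is large.

The identity \eqref{eq:final} holds for any $H,u\in C_c^\infty(U)$ and any $b\in\cg(U)$, and all its terms depend smoothly on them. For $s\in[1/2,1]$ we apply it to $H_s$ and to a path from $(0,\id)$ to $(u,b)$. At $s=1/2$ it reads $\id=[g,\id][\id,\id]$. For $s\in[0,1/2]$ we keep this form and join the identity to $g$.
\end{proof}

\section{The obstruction in genus one: proof of theorem \ref{thm:obs}}\label{sec:obs}

We recall four properties of the ECH capacities $c_N$ of Hutchings \cite{Hu}.
\begin{enumerate}
\item They are monotone under symplectic embeddings of Liouville domains.
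\item If $Y$ is a disjoint union of $N$ copies of $X$, then $c_N(Y)\geq Nc_1(X)$.
\item For a smooth star-shaped domain, $c_1(X)$ is positive and is a finite sum of periods of closed Reeb orbits. So $c_1(X)\geq T$.
\item For a polydisk, $c_N(D(a)\times D(K))$ is the minimum of $ap+Kq$ over integers $p,q\geq0$ with $(p+1)(q+1)\geq N+1$.
\end{enumerate}

A surface of genus one with boundary embeds in a torus of slightly larger area. So we may assume that $\Sigma(A)=\R^2/(\Z\times A\Z)$. As $X$ is simply connected, the embedding lifts to $\R^2\times D(K)$, and the translates of the lift by the lattice are pairwise disjoint. There is a constant $C$ such that, for every $n$, some $n^2$ of these translates lie over a rectangle of area $A(n+C)^2$.

Fix an integer $p\geq0$. Take $N=n^2$ and $q=\lfloor N/(p+1)\rfloor$, so that $(p+1)(q+1)\geq N+1$. The four properties give
$$
n^2T\leq A(n+C)^2p+\frac{Kn^2}{p+1}.
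$$
Letting $n\to\infty$ we get $T\leq Ap+K/(p+1)$. With $p=\lfloor\sqrt{K/A}\rfloor$ this yields $T\leq2\sqrt{AK}$.

Finally, Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS} constructed tight contact forms on $S^3$ with $T=1$ and arbitrarily small volume. Every tight contact form on $S^3$ is induced on the boundary of a star-shaped domain, whose volume is half the contact volume. This proves the last assertion.\hfill$\square$

\section{Squeezing: proof of theorem \ref{thm:main}}\label{sec:constr}

It remains to enclose $X$ in a cap whose holonomy is generated by a function of small integral. We start from a large polydisk around $X$. We then push its boundary inwards along thin tubes, until it has swept out almost all of the complement of $X$.

\begin{proposition}\label{prop:fold}
Let $X\subset\C^2$ be compact with connected complement, and let $V>\vol X$. There are a disc $U=D(k)$ and a smooth path $H_s\in C_c^\infty(U)$, with $H_s=0$ for $s\leq1/2$ and $\int_UH_1<V$, that have the following property. For every $K\geq k$ and all sufficiently small $c>0$, there is a smooth family of caps $Z^s\subset\C\times D(K)$, of area $c$ and holonomy $\phi_{H_s}$, such that $Z^0$ is trivial and $X\subset\Int Z^1$.
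\end{proposition}

\begin{proof}
Choose a polydisk $D(\Lambda)\times D(k_0)$ containing $X$, and let $W$ be the complement of $X$ in it. Then $W$ is connected, and $\vol W=\Lambda k_0-\vol X$. Fix a small $\eta>0$. Choose $k>k_0$ and a function $G\in C_c^\infty(D(k))$ such that
$$
G\geq0,\qquad G=\Lambda\ \text{ on }D(k_0),\qquad\textstyle\int G<\Lambda k_0+\eta .
$$

\textbf{Step 1 (boxes and tubes).} We choose disjoint closed boxes $P_1,\dots,P_M$ in $W$, of total volume at least $(1-\eta)\vol W$. Each is the product of a square of area $v$ in the $z$-plane with a square of area $\rho$ in the $w$-plane, and $3\rho<\eta v$. To find them, first almost fill $W$ by small cubes, and then subdivide their second factors. Put $\ell=v-3\rho$. Each box has affine coordinates in which $\omega=d\tau\wedge d\sigma+dx\wedge dy$ and
$$
P_\nu=\{-\ell\leq\tau\leq3\rho,\ \ 0\leq\sigma\leq1,\ \ 0\leq x\leq1,\ \ 0\leq y\leq\rho\}.
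$$

Pick distinct points $t_\nu\in\R/\Z$. The complement of the boxes in $W$ is connected. So we can join the corners $(3\rho,0,0,0)$ of the boxes to the boundary points $j(\Lambda,t_\nu,0)$ by disjoint embedded arcs through this complement. We take each arc to leave its box in the $\tau$-direction and to arrive in the $r$-direction.

By the symplectic neighbourhood theorem for an arc, relative to its ends, there are $S>3\rho$, $\delta\in(0,1/3)$, and disjoint symplectic embeddings
$$
\kappa_\nu:[3\rho,S+\delta)\times(-\delta,\delta)^3\to\C^2
$$
with the following properties:
\begin{itemize}
\item near $\tau=3\rho$, the map $\kappa_\nu$ is the coordinate chart of $P_\nu$;
\item for $3\rho<\tau<S$, its image lies in $W$ and misses the boxes;
\item for $\tau>S-\delta$, we have $\kappa_\nu(\tau,\sigma,x,y)=j(\Lambda+\tau-S,\,t_\nu+\sigma,\,(x,y))$.
\end{itemize}

\textbf{Step 2 (passing a box through its tube).} Let $n$ be a large integer. Choose disjoint open intervals $J_0<J_1<\dots<J_{n-1}$ in $(\delta/2,\delta)$, and define planar domains
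$$
T_i=\big((-\ell,0)\times(0,1)\big)\cup\big((-\ell,S+\delta)\times J_i\big),\qquad F_0=(0,1/n)\times(0,\rho).
$$
Let $\alpha(\tau)$ increase from $0$ for $\tau\leq0$ to $1$ for $\tau\geq2\rho$, with $\alpha'\leq2/(3\rho)$. Let $\gamma(\tau)$ increase from $0$ for $\tau\leq2\rho$ to $\frac12\log n$ for $\tau$ near and beyond $3\rho$, with $\gamma'\leq(\log n)/\rho$. A direct computation shows that the maps
\begin{align*}
\Phi_i(\tau,\sigma,x,y)&=\Big(\tau,\ \sigma+\tfrac in\alpha'(\tau)\,y,\ x+\tfrac in(1-\alpha(\tau)),\ y\Big),\\
\Psi(\tau,\sigma,x,y)&=\Big(\tau,\ \sigma-\gamma'(\tau)\,xy,\ e^{\gamma(\tau)}x,\ e^{-\gamma(\tau)}y\Big)
\end{align*}
are symplectomorphisms of $\R^4$.

We claim that the sets $\Phi_i(T_i\times F_0)$ are pairwise disjoint. For $\tau\leq0$, the $i$-th set lies in $\{i/n<x<(i+1)/n\}$. For $\tau>0$, compare two points with the same coordinates $\tau$ and $y$, belonging to the $i$-th and $i'$-th sets with $i<i'$. The first has the smaller $\sigma$-coordinate, because $J_i<J_{i'}$ and $\alpha'y\geq0$. This proves the claim.

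Next we locate the sets $\Psi\Phi_i(T_i\times F_0)$. For $0\leq\tau\leq2\rho$ we have $0<\sigma<\delta+2/3<1$ on them. For $2\rho\leq\tau\leq3\rho$, the map $\Psi$ lowers $\sigma$ by at most $(\log n)/n$, which is less than $\delta/2$ for large $n$. So their parts in $\{\tau\leq3\rho\}$ lie in $P_\nu$. For $\tau\geq3\rho$ they are the sets $[3\rho,S+\delta)\times J_i\times F$, where
$$
F=(0,n^{-1/2})\times(0,\rho n^{-1/2}).
$$
For large $n$ these lie in the domain of $\kappa_\nu$.

We identify $F$ with $F_0$ linearly. We then compose $\Psi\Phi_i$ with the chart of $P_\nu$ for $\tau\leq3\rho$, and with $\kappa_\nu$ for $\tau\geq3\rho$. This gives symplectic embeddings with disjoint images
$$
\iota_{\nu,i}:T_i\times F\to\C^2,\qquad1\leq\nu\leq M,\quad0\leq i<n.
$$
They send $\{\tau<S\}$ into $W$. Near $\tau=S$ they are given by $(\tau,\sigma,w)\mapsto j(\Lambda+\tau-S,t_\nu+\sigma,w)$.

\textbf{Step 3 (the caps).} Choose a bump function $\beta_{\nu,i}\geq0$ on $\R/\Z$, of integral $\ell$, whose support is a closed interval $I_{\nu,i}\subset t_\nu+J_i$. The planar set
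$$
E_{\nu,i}=\{(r,t):t\in I_{\nu,i},\ \Lambda-\beta_{\nu,i}(t)\leq r\leq\Lambda\}
$$
has area $\ell$, and the simply connected domain $T_i\cap\{\tau<S\}$ has larger area. By Moser's theorem, a neighbourhood of $E_{\nu,i}$ has an area-preserving embedding into $T_i$ with two properties. It sends the points of $E_{\nu,i}$ with $r<\Lambda$ into $\{\tau<S\}$, and it equals $(r,t)\mapsto(S+r-\Lambda,t-t_\nu)$ near $r=\Lambda$. Composing with $\iota_{\nu,i}$, we get a symplectic embedding of a neighbourhood of $E_{\nu,i}\times F\subset M_{\id}$ that equals $j$ near $r=\Lambda$.

Let $\beta=\sum\beta_{\nu,i}$. Choose $\chi\in C_c^\infty(F)$ with $0\leq\chi\leq1$ and $\int\chi\geq(1-\eta)\rho/n$. For small $c>0$ consider
$$
\mathcal R=\{c+G(w)-\beta(t)\chi(w)\leq r\leq c+G(w)\}\subset M_{\id}.
$$
We define $\iota$ near $\mathcal R$ by the embeddings just constructed near the points of $E_{\nu,i}\times\supp\chi$, and by $j$ elsewhere. The two definitions agree on the overlap.

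The points of $\mathcal R$ with $w\in\supp\chi$ and $r<\Lambda$ are mapped injectively into $W$. All other points of $\mathcal R$ are mapped by $j$, to points outside $D(\Lambda)\times D(k_0)$. Hence $\iota$ is a symplectic embedding of a neighbourhood of $\mathcal R$, and $\iota(\mathcal R)$ misses $X$.

We can now describe the family of caps. It is trivial for $s\leq1/2$. It then runs through the caps $Z_{\theta G}(c)$, $0\leq\theta\leq1$, the last of which contains $X$ in its interior. Finally it runs through the regions bounded by
$$
\iota\big(\{r=c+G-\theta\beta\chi\}\big),\qquad0\leq\theta\leq1,
$$
with collars $\iota\circ\Theta_{G-\theta\beta\chi}$. These hypersurfaces form an isotopy that never meets $X$, so $X$ stays in the interior.

Since $G$ is constant near $\supp\chi$, the functions $G$ and $\chi$ Poisson commute. So the holonomy in the last stage is the time-one map of the autonomous Hamiltonian $G-\theta(\int\beta)\chi$. This defines the path $H_s$, which does not depend on $c$ or $K$. As $\int\beta=Mn\ell$ and $\ell>(1-\eta)v$, we get
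$$
\int H_1\leq\Lambda k_0+\eta-(1-\eta)M\ell\rho\leq\Lambda k_0+\eta-(1-\eta)^3\vol W .
$$
The right side tends to $\vol X$ as $\eta\to0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}:} Choose $\vol X<V_1<V_2<V$. Proposition \ref{prop:fold}, applied with $V_1$, gives a path $H_s$ with $\int H_1<V_1$. For all $K$ larger than some $K_0$, Proposition \ref{prop:comm} provides a relation \eqref{eq:rel} for $\phi_s=\phi_{H_s}$, with $\max(-Q_1)<V_1/K$.

Fix such a $K$, and take the caps $Z^s$ with $c<(V_2-V_1)/K$. The surface $\Sigma(V/K)$ contains a subsurface of genus $2$ and area $V_2/K$ with one boundary component. Inequality \eqref{eq:area} holds for this subsurface at $s=1$. By Proposition \ref{prop:glue}, $\Int Z^1$ embeds into $\Sigma(V/K)\times D(K)$. This open set contains $X$, and it is diffeomorphic to $\Int Z^0=D(c)\times D(K)$ by isotopy extension.\hfill$\square$

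\section{Balls and Lagrangian tori}\label{sec:appl}

\paragraph{Proof of theorem \ref{thm:ball}.} In $\C P^2$ with lines of area $R_0$, take a smooth curve of degree $d$ and a line $S_\infty$ transverse to it. Blow up $d^2$ points of the curve away from $S_\infty$, with capacity $\eps=\theta R_0$, where $\theta>0$ is small and fixed. The proper transform $C$ is a symplectic surface of genus $(d-1)(d-2)/2\geq3$, self-intersection zero, and area
$$
A=d(R_0-d\eps).
$$
After a small isotopy, $C$ has a product neighbourhood $C\times D(\delta)$ that $S_\infty$ and the exceptional spheres meet in discs $\{\mathrm{pt}\}\times D(\delta)$.

We inflate along $C$ as in \cite{LM}, that is, we replace $D(\delta)$ by $D(\delta+K)$ in this neighbourhood. The exceptional spheres now have area $\eps+K$, and $S_\infty$ has area $R_0+dK$. Blow the exceptional spheres down. The result is diffeomorphic to $\C P^2$ and contains a symplectic sphere $S_\infty$ of self-intersection one. By the theorem of Gromov and McDuff \cite{Gr,Mc}, this pair is a standard projective plane with a line. Therefore $B(R_0+dK)$ contains $d^2$ disjoint closed balls of capacity $\eps+K$. It also contains, disjoint from them, the product $C^\circ\times D(K)$, where $C^\circ$ is $C$ with finitely many points removed.

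Given a large $R$, we set $R_0=(R-d\kappa)/(1-d\theta)$ and $K=\kappa-\eps$. Then $R_0+dK=R$ and $\eps+K=\kappa$. Since $R-d\kappa=2V/(R+d\kappa)$, we see that $\eps\to0$, $K\to\infty$ and
$$
AK=\frac{2dV(\kappa-\eps)}{R+d\kappa}\longrightarrow V
$$
as $R\to\infty$. Fix $V'$ with $\vol X<V'<V$. For large $R$, the surface $C^\circ$ contains a compact subsurface of genus $2$ and area $V'/K$. Theorem \ref{thm:main} then embeds $X$ into $C^\circ\times D(K)$.\hfill$\square$

\paragraph{Proof of theorem \ref{thm:lag}.} The solid torus $X=\overline{D(N+1)}\times\partial D(1)$ has measure zero and connected complement. By Theorem \ref{thm:main}, for large $K$ a contractible neighbourhood $\mathcal U$ of $X$ embeds into $\Sigma(V/K)\times D(K)$. Let $L$ be the image of $L(1,1)\subset X$. The target is aspherical, so the area and Maslov index of a disc with boundary on $L$ can be computed in $\mathcal U$. This gives the first assertion.

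By \eqref{eq:lanes}, there is a Hamiltonian $F_t(z)$ with compact support in $D(N+1)$ whose time-one map $g$ makes the circles $g^i(\partial D(1))$, $0\leq i<N$, pairwise disjoint. Let $\chi(w)$ be equal to $1$ near $\partial D(1)$, with support so thin that $\chi(w)F_t(z)$ is compactly supported in $\mathcal U$. The time-one map of $\chi F$ agrees with $g\times\id$ on $X$. We transport it to the target and extend it by the identity to obtain $\psi$.\hfill$\square$

\end{document}
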